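\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{Pleba\'nski equations and Einstein four-manifolds with finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The curvature of a Yang--Mills instanton is a self-dual, covariantly closed 2-form. The Pleba\'nski description of an Einstein 4-manifold provides two such forms, the curvature $F^i$ and the triple $\Sigma^i$, and they are proportional exactly when $W^+=0$. When the scalar curvature is non-negative, both lie in the kernel of a Dirac operator that has no cokernel. The equivariant index theorem then turns finite symmetry into rigidity, with no assumption on the sectional curvature. We prove that an Einstein metric of non-negative scalar curvature on $S^4$ is round if it is invariant under a subgroup of ${\rm SO}(5)$ with finite centraliser, for example the coordinate sign changes. The corresponding statement holds on $\CP^2$. For a non-round Einstein metric of non-negative scalar curvature on any homology 4-sphere, we show that the orientation-preserving isometry group embeds in ${\rm U}(2)$ or in ${\rm SO}(2)\times{\rm SO}(3)$. As an application, the static cosmic no-hair conjecture holds for solutions with two reflection symmetries.
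\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The curvature $F$ of a self-dual connection on a 4-manifold solves a linear equation: it is a self-dual Lie algebra valued 2-form with $d_AF=0$. Forms of this kind lie in the kernel of a twisted Dirac operator. Atiyah, Hitchin and Singer \cite{AHS} showed how such kernels can be computed by combining a vanishing theorem with the index theorem. For a general instanton, knowing that there is only one solution would say little about $F$. The starting point of this paper is that for an Einstein metric it says a great deal, because a second solution is always present.

Let us recall the Pleba\'nski description \cite{Pl,KS}. All 4-manifolds below are smooth, closed, connected and oriented. A metric $g$ determines the bundle $E=\Lambda^+$, a tautological $E$-valued 2-form $\Sigma^i$, $i=1,2,3$, and a connection $A$ on $E$ with $d_A\Sigma^i=0$. The metric is Einstein if and only if the curvature of $A$ is self-dual:
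\begin{equation}\label{pleb}
F^i=(\Psi^{ij}+\lambda\,\delta^{ij})\,\Sigma^j .
\end{equation}
Here the symmetric tracefree matrix $\Psi$ and the constant $\lambda$ are fixed non-zero multiples of the self-dual Weyl curvature $W^+$ and of the scalar curvature $s$. So $F$ and $\Sigma$ are both self-dual and covariantly closed, and both are preserved by every orientation-preserving isometry. If there is no room for two independent invariant solutions, then $W^+=0$.

Krasnov and Shaw \cite{KS} linearised these equations at a hyper-K\"ahler metric and assembled the resulting elliptic complex into Dirac operators. Their operator $D_{12}$ is the Dirac operator on $E$-valued 1-forms that acts on one of the two spinor indices of the form. We use the one that acts on the other index, and we allow any Einstein background. Its relevant summand is
\[
D_3:\Gamma(S_+\otimes S^3_+)\longrightarrow\Gamma(S_-\otimes S^3_+),
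\]
where $S_\pm$ are the spinor bundles and $S^k_+=\Sym^kS_+$. This operator is defined whether or not $M$ is spin. We write $\chi$ and $\tau$ for the Euler characteristic and the signature.

\begin{theorem}\label{A}
Let $(M,g)$ be a non-flat Einstein 4-manifold with $s\ge0$, and let $G$ be a compact group of orientation-preserving isometries. Then $D_3$ is surjective, and its kernel $\HH_3$ has dimension $5\chi+7\tau$. As a representation of $G$, this kernel is the equivariant index of $D_3$, and so depends only on the smooth action. It contains $W^+$. In particular, if the equivariant index has no trivial summand, then $W^+\equiv0$.
\end{theorem}

The argument is a relative of Hopf's proof that a constant mean curvature sphere is round, with $W^+$ in the place of the holomorphic quadratic differential. On $S^4$ the space $\HH_3$ has dimension ten rather than zero, and symmetry is what removes these ten dimensions.

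Some hypothesis is needed, since non-round Einstein metrics on $S^4$ with an isometric circle action have recently been constructed \cite{Kerr}. The known rigidity theorems assume either a curvature condition \cite{GL,OA} or a continuous group that reduces the equations to one or two variables. Uniqueness on $S^4$ is proved in \cite{Br} for actions of cohomogeneity one, and in \cite{BL,LS,CD} for actions of a 2-torus. The paper \cite{LS} also treats $\CP^2$. Our second statement shows that a finite group is enough.

\begin{theorem}\label{B}
Let $(M,g_0)$ be the round $S^4$ or the Fubini--Study $\CP^2$. Let $G$ be a closed group of orientation-preserving isometries of $g_0$ that leaves no non-zero Killing field of $g_0$ invariant. Then every $G$-invariant Einstein metric on $M$ with $s\geq 0$ is isometric to a multiple of $g_0$.
\end{theorem}

On $S^4$ the hypothesis says that $G$ has finite centraliser in ${\rm SO}(5)$. It holds for the diagonal matrices in ${\rm SO}(5)$. It also holds for the group of order ten generated by $(z,w,x)\mapsto(\zeta z,\zeta^2w,x)$, $\zeta=e^{2\pi i/5}$, and $(z,w,x)\mapsto(\bar z,\bar w,x)$ on $\C^2\oplus\R$. On $\CP^2$ it holds for every group that acts irreducibly on $\C^3$.

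For finite $G$, Theorem \ref{B} is a uniqueness theorem for the orbifold $M/G$: if its standard metric has no Killing fields, then all its Einstein metrics with $s\ge0$ are locally symmetric. The statement for spheres fails in dimensions $5$ to $9$, where B\"ohm's non-round metrics \cite{Bo} are invariant under all coordinate sign changes.

The action does not have to be linear. For groups of commuting involutions the index can be computed on any 4-manifold. Let $n(G)$ be the sum, over the non-trivial elements of $G$, of their numbers of isolated fixed points. Let $b^+_G$ be the dimension of the space of $G$-invariant self-dual harmonic 2-forms.

\begin{theorem}\label{C}
Let $(M,g)$ be an Einstein 4-manifold with $s\ge0$, and let $G\cong\Z_2^r$ be a group of orientation-preserving isometries. If $W^+\not\equiv0$, then
\begin{equation}\label{ineq}
(3+2b^+_G)\,|G|\ \le\ 6\chi+8\tau+2n(G).
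\end{equation}
Moreover:
\begin{itemize}
\item[(i)] If $M$ has the mod 2 homology of $S^4$, and either $r=4$, or $r=3$ and $G$ has a fixed point, then $(M,g)$ is a round sphere.
\item[(ii)] If $M$ has the mod 2 homology of $\CP^2$ and $r=3$, then $(M,g)$ is a Fubini--Study $\CP^2$.
\end{itemize}
\end{theorem}

The inequality is sharp. In Section \ref{sec:two} we also explain how it recovers the toric uniqueness theorems on $S^4$ and $\CP^2$, using only eight of the symmetries.

Our last theorem makes no assumption on the group or on its action.

\begin{theorem}\label{D}
Let $g$ be an Einstein metric with $s\ge0$ on an integral homology 4-sphere $M$, and let $G$ be its group of orientation-preserving isometries.
\begin{itemize}
\item[(i)] There is an injective homomorphism $\rho:G\to{\rm SO}(5)$ whose restriction to each isotropy group $G_p$ is the representation $T_pM\oplus\R$.
\item[(ii)] If $(M,g)$ is not a round sphere, then $\rho(G)$ lies in a conjugate of ${\rm U}(2)$ or of ${\rm SO}(2)\times{\rm SO}(3)$.
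\item[(iii)] If some $G_p$ fixes no non-zero vector and no non-zero 2-form at $p$, then $(M,g)$ is a round sphere.
\end{itemize}
\end{theorem}

Thus a finite group of orientation-preserving isometries of a non-round metric is a central cyclic extension of a cyclic, dihedral or polyhedral group. Part (iii) shows that the symmetry at a single point can determine the whole metric.

There is a consequence for Lorentzian solutions. A \emph{static triple} is a compact Riemannian 3-manifold $(Y,h)$ with non-empty boundary, together with a function $V$ that is positive in the interior, vanishes on $\partial Y$, and satisfies
\[
\nabla^2V=V({\rm Ric}_h-3h),\qquad \Delta V=-3V .
\]
The cosmic no-hair conjecture of Boucher, Gibbons and Horowitz \cite{BGH}, in its simply connected form, asserts that if $\partial Y$ is connected then $Y$ is the de Sitter hemisphere. By a \emph{reflection} we mean an orientation-reversing isometric involution of $Y$ with a fixed point on $\partial Y$.

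\begin{corollary}\label{E}
A simply connected static triple with connected boundary and two distinct reflections is the de Sitter hemisphere.
\end{corollary}

The analytic ingredients are classical. The vanishing argument is of the type used in \cite{AHS}. The index $5\chi+7\tau$ occurs in the classification of positive half conformally flat Einstein manifolds \cite{Hi,FK}, \cite[13.30]{Be}, and in the deformation theory of such metrics \cite{Fi}. There $W^+=0$ is the hypothesis. The harmonicity of $W^+$ is central to the gap theorems of Gursky and LeBrun \cite{GL}. What is new here, as far as we know, is to place $W^+$ in the kernel and to obtain $W^+=0$ as the conclusion of an equivariant index computation. For finite groups, abstract embeddings into ${\rm SO}(5)$ as in Theorem \ref{D}(i) are known by topological methods \cite{MZ,CKS}. We need the particular embedding supplied by the Dirac operator in order to prove (ii).

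We do not treat negative scalar curvature, where the vanishing theorem is not available. We also do not claim that every group permitted by Theorem \ref{D} occurs.

\section{Decomposition of $E$-valued differential forms}

This section collects standard material, see \cite{AHS,Be,KS}. Real bundles are complexified whenever they are compared with spinor bundles.

\subsection{Spinors and curvature}

We have $\Lambda^1=S_+\otimes S_-$ and $E=\Lambda^+=S^2_+$, and therefore
\begin{equation}\label{decomp}
S_+\otimes S_+=\C\oplus\Lambda^+,\qquad S_+\otimes E=S^3_+\oplus S_+,\qquad
\Lambda^+\otimes E=S^4_+\oplus S^2_+\oplus\C .
\end{equation}
Write an element of $\Lambda^+\otimes E$ as $B^i=B^{ij}\Sigma^j$. Its three components are then the symmetric tracefree, antisymmetric and trace parts of $B^{ij}$. In particular $W^+$ is a section of $S^4_+$.

For an Einstein metric
\begin{equation}\label{GB}
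2\chi+3\tau=\frac1{4\pi^2}\int_M\Big(2|W^+|^2+\frac{s^2}{24}\Big),\qquad
\tau=\frac1{12\pi^2}\int_M\big(|W^+|^2-|W^-|^2\big).
\end{equation}
We use the theorem of Hitchin and of Friedrich--Kurke \cite{Hi,FK}, \cite[13.30]{Be}: an Einstein 4-manifold with $s>0$ and $W^+\equiv0$ is a round $S^4$ or a Fubini--Study $\CP^2$ with the reversed orientation.

\begin{lemma}\label{standard}
Let $(M,g)$ be Einstein with $s\ge0$ and $W^+\equiv0$. If $(\chi,\tau)=(2,0)$, it is a round sphere. If $(\chi,\tau)=(3,-1)$, it is a Fubini--Study $\CP^2$.
\end{lemma}

\begin{proof}
In both cases $2\chi+3\tau>0$, so $s>0$ by \eqref{GB}, and the theorem just quoted applies.
\end{proof}

\subsection{The Dirac operators}

For any metric, let
\[
D_k:\Gamma(S_+\otimes S^k_+)\to\Gamma(S_-\otimes S^k_+),\qquad \HH_k=\ker D_k,
\]
be the Dirac operator twisted by $S^k_+$ with its Levi-Civita connection. For odd $k$ both bundles are associated with the oriented frame bundle, so $D_k$ exists on every $M$ and commutes with orientation-preserving isometries. Even $k$ will be used only on spin manifolds.

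We have ${\rm ch}_2(S_+)=\frac14(2\chi+3\tau)$ and ${\rm ch}_2(S^k_+)=\frac16k(k+1)(k+2)\,{\rm ch}_2(S_+)$. The index theorem therefore gives
\begin{equation}\label{index}
{\rm ind}\,D_k=\frac{k(k+1)(k+2)}{24}\,(2\chi+3\tau)-\frac{k+1}{8}\,\tau .
\end{equation}
In particular ${\rm ind}\,D_3=5\chi+7\tau$.

Let $U$ be a Euclidean vector bundle with a metric connection $A$. After its two summands are rescaled by non-zero constants, the Dirac operator twisted by $S_+\otimes U$ is
\begin{equation}\label{PU}
P_U:\Gamma(U)\oplus\Gamma(\Lambda^+\otimes U)\to\Gamma(\Lambda^1\otimes U),\qquad
P_U(\phi,B)=d_A\phi+d_A^*B ,
\end{equation}
see \cite[\S6]{AHS}. For the trivial line bundle this is $D_1$. Thus $\HH_1$ consists of the constants and the self-dual harmonic 2-forms, and the cokernel of $D_1$ consists of the harmonic 1-forms. For $U=E$, the parallel splitting in \eqref{decomp} gives
\begin{equation}\label{split}
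P_E=D_3\oplus D_1 .
\end{equation}
The adjoint of $P_E$ sends $a$ to $(d_A^*a,d_A^+a)$. The antisymmetric part of $d_A^+a$ is the last operator of the Pleba\'nski complex \cite{KS}.

\section{Proof of Theorem A}

\subsection{Vanishing of the cokernel}

\begin{proposition}\label{vanish}
Let $(M,g)$ be a non-flat Einstein 4-manifold with $s\ge0$. Then $D_k$ is surjective for odd $k$. If $M$ is spin and $\tau=0$, then $D_k$ is surjective for every $k\ge0$.
\end{proposition}

\begin{proof}
The Lichnerowicz formula \cite[II.8.17]{LM} on $S_-\otimes S^k_+$ reads
\[
D_kD_k^*=\nabla^*\nabla+\frac s4+c(F_k).
\]
Here $F_k$ is the curvature of $S_+^k$, and its 2-form part acts by Clifford multiplication on $S_-$. The form $F_k$ is the image of $F$ under a representation of $\mathfrak{su}(2)$, so it is self-dual by \eqref{pleb}. Self-dual forms act by zero on $S_-$. Hence
\[
\|D_k^*a\|^2=\|\nabla a\|^2+\frac s4\|a\|^2 .
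\]
Suppose that $D_k^*a=0$. If $s>0$, then $a=0$.

If $s=0$, then $a$ is parallel, and so is annihilated by the curvature. The curvature operator of a Ricci-flat metric sends $\theta\in\Lambda^\pm$ to $W^\pm(\theta)\in\mathfrak{su}(2)_\pm$. A non-zero element of $\mathfrak{su}(2)_-$ acts invertibly on $S_-\otimes S^k_+$. For odd $k$ so does a non-zero element of $\mathfrak{su}(2)_+$, because $S_+^k$ has no zero weight. Thus $a=0$ if $W^-\not\equiv0$, and also if $k$ is odd and $W^+\not\equiv0$. Since $g$ is not flat, one of $W^\pm$ is not identically zero. If $\tau=0$, then neither is identically zero, by \eqref{GB}.
\end{proof}

\subsection{The Weyl curvature lies in the kernel}

Put $B^i=\Psi^{ij}\Sigma^j=F^i-\lambda\Sigma^i$. The Bianchi identity and $d_A\Sigma=0$ give $d_AB=0$. Since $B$ is self-dual, this is the same as $d_A^*B=0$, so $P_E(0,B)=0$.

The section $B$ takes values in $S^4_+$. The domain $S_+\otimes S_+$ of the second summand in \eqref{split} contains no copy of $S_+^4$. Therefore $B$ lies in the domain of $D_3$, and $W^+\in\HH_3$.

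\subsection{The equivariant index}

By Proposition \ref{vanish}, the equivariant index of $D_3$ is the representation $\HH_3$, and its dimension is given by \eqref{index}. Any two $G$-invariant metrics are joined by a segment of $G$-invariant metrics, and the equivariant index is constant along such a path. Finally, $W^+$ is fixed by $G$. So if $W^+\not\equiv0$, it spans a trivial summand of $\HH_3$. This proves Theorem \ref{A}. \qed

\section{The character at an involution}

Let $t_k$ denote the character of the equivariant index of $D_k$. The fixed set of an orientation-preserving involution $\sigma\ne1$ consists of $n_\sigma$ isolated points and a closed surface $X_\sigma$. The surface may be empty, disconnected or non-orientable. Let $X_\sigma\cdot X_\sigma$ be its normal Euler number. The Lefschetz and $G$-signature formulas \cite[\S6]{AS} state that
\begin{equation}\label{LS}
L(\sigma)=n_\sigma+\chi(X_\sigma),\qquad \Sign(\sigma)=X_\sigma\cdot X_\sigma .
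\end{equation}

\begin{proposition}\label{inv}
We have $t_3(\sigma)=n_\sigma-\chi(X_\sigma)-X_\sigma\cdot X_\sigma$.
\end{proposition}

\begin{proof}
The Euler and signature operators are the Dirac operator twisted by $S_+-S_-$ and by $S_++S_-$ respectively. So for an equivariant bundle $U$, the index character of $P_U$ is half the sum of the index characters of these two operators twisted by $U$.

We apply the fixed point theorem \cite{AS} to each. For the Euler operator, a fixed component $Z$ contributes $\chi(Z)\tr(\sigma|U)$. For the signature operator, an isolated point contributes a multiple of $\cot^2(\pi/2)=0$. Along a fixed surface the signature density is a multiple of the normal Euler class, which already has top degree. So only the degree zero part of the equivariant Chern character of $U$ enters, and $Z$ contributes $(Z\cdot Z)\tr(\sigma|U)$.

By \eqref{split}, we obtain $t_3$ by taking $U=E$ and subtracting the result for the trivial line bundle. At an isolated point $d\sigma=-1$, so $\tr(\sigma|E)-1=2$. On $X_\sigma$ the eigenvalues on $E$ are $1,-1,-1$, so $\tr(\sigma|E)-1=-2$. The formula follows.
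\end{proof}

\section{The standard actions}

We now prove Theorem \ref{B}. Orient $M$ so that $b^+=0$. We first identify $\HH_3$ for the metric $g_0$, as a representation of its full orientation-preserving isometry group.

\subsection{The sphere}

Here $\HH_3$ is a representation of ${\rm SO}(5)$ of dimension $10$. The irreducible representations of dimension at most $10$ are the trivial, the standard and the adjoint ones. The involution $\sigma={\rm diag}(1,1,1,-1,-1)$ fixes a 2-sphere with trivial normal bundle, so $t_3(\sigma)=-2$. Its trace is $1$ in both the trivial and the standard representation. Hence $\HH_3\cong\mathfrak{so}(5)\otimes\C$.

\subsection{The projective plane}

Here $\HH_3$ has dimension $15-7=8$, and the isometry group is ${\rm PU}(3)\rtimes\Z_2$. The irreducible representations of ${\rm PU}(3)$ of dimension at most $8$ are the trivial and the adjoint ones. A holomorphic involution fixes a point and a sphere of self-intersection $-1$, so its trace is $1-2+1=0$. Hence $\HH_3$ restricts to the adjoint representation of ${\rm PU}(3)$.

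By Schur's lemma there are two extensions to the full group, and they differ in the sign with which complex conjugation $c$ acts. The fixed set of $c$ is $\mathbb{RP}^2$. Since $c$ acts by $-1$ on the negative definite space $H^2(M;\R)$, we have $\Sign(c)=1$. So $t_3(c)=-1-1=-2$, which is the trace of $X\mapsto\bar X$ on $\mathfrak{su}(3)$. Hence $\HH_3\cong\mathfrak{su}(3)\otimes\C$.

\subsection{Proof of Theorem B}

In both cases the equivariant index is the complexified space of Killing fields of $g_0$. By hypothesis, its restriction to $G$ has no trivial summand. A $G$-invariant Einstein metric with $s\ge0$ is not flat, because $\chi>0$. It therefore has $W^+\equiv0$ by Theorem \ref{A}, and Lemma \ref{standard} completes the proof. \qed

\section{Groups of commuting involutions}\label{sec:two}

In this section we prove Theorem \ref{C}.

\subsection{The inequality}

Assume that $W^+\not\equiv0$. The character of $D_1$ is $t_1=\frac12(L+\Sign)$. By Proposition \ref{vanish} it is the character of $\HH_1$, so its average over $G$ is $1+b^+_G$. Proposition \ref{inv} and \eqref{LS} give
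\[
t_3(\sigma)+2t_1(\sigma)=2n_\sigma\quad(\sigma\neq1),\qquad t_3(1)+2t_1(1)=6\chi+8\tau .
\]
Averaging over $G$, we obtain
\begin{equation}\label{exact}
\dim\HH_3^G=\frac{6\chi+8\tau+2n(G)}{|G|}-2-2b^+_G .
\end{equation}
The left-hand side is at least $1$ by Theorem \ref{A}. This is \eqref{ineq}.

\subsection{Mod 2 homology spheres}

By Smith theory \cite{Bre}, the fixed set of each subgroup $H\subset G$ is a mod 2 homology sphere of some dimension $d(H)\ge-1$, where $-1$ means that it is empty. Borel's formula \cite[Ch.~XIII]{Bor} states that
\[
4-d(G)=\sum_{[G:H]=2}\big(d(H)-d(G)\big).
\]
The left-hand side is positive, so some subgroup of index two has a fixed point. The case $r=4$ thus reduces to the case where $r=3$ and $G$ fixes a point $p$.

In that case $G$ acts on $T_pM$, in a suitable basis, as the group of all diagonal matrices in ${\rm SO}(4)$. Six of its involutions fix a surface through $p$. Their fixed sets are connected, so they have no isolated fixed points. The seventh has $p$ as an isolated fixed point, so it fixes exactly two points. Thus $n(G)=2$, and \eqref{ineq} would read $24\le16$. So $W^+\equiv0$, and Lemma \ref{standard} gives (i).

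\subsection{Mod 2 homology projective planes}

Every diffeomorphism of $M$ preserves orientation, and we may orient $M$ so that $(\chi,\tau)=(3,-1)$. Each $\sigma\ne1$ acts on $H^2(M;\R)=\R$ by a sign. Hence $\Sign(\sigma)=\pm1$, and $X_\sigma$ is non-empty by \eqref{LS}. The fixed set has odd Euler characteristic, and its total mod 2 Betti number is at most $3$ by the Smith inequality. There are two possibilities:
\begin{itemize}
\item $X_\sigma=S^2$, $n_\sigma=1$, $L(\sigma)=3$, and $\sigma$ acts trivially on $H^2(M;\R)$;
\item $X_\sigma=\mathbb{RP}^2$, $n_\sigma=0$, $L(\sigma)=1$, and $\sigma$ acts by $-1$.
\end{itemize}

Since $\chi$ is odd, the 2-group $G$ has a fixed point $p$. It again acts on $T_pM$ by all diagonal matrices in ${\rm SO}(4)$. We claim that $G$ acts non-trivially on $H^2(M;\R)$. Take $\sigma={\rm diag}(1,1,-1,-1)$. If $X_\sigma=\mathbb{RP}^2$, we are done. Otherwise $X_\sigma$ is a sphere through $p$ with non-zero self-intersection, and ${\rm diag}(1,-1,1,-1)$ preserves it and reverses its orientation. This proves the claim.

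It follows that exactly three involutions are of the first kind, so $n(G)=3$. Again \eqref{ineq} would read $24\le16$. So $W^+\equiv0$, and Lemma \ref{standard} gives (ii). \qed

\subsection{Examples}

Take the product Einstein metric on $S^2\times S^2\subset\R^3\times\R^3$, and let $G\cong\Z_2^5$ consist of the orientation-preserving sign changes. Then $b_G^+=0$. The only elements with isolated fixed points are the nine products of two half-turns, so $n(G)=36$. Both sides of \eqref{ineq} equal $96$.

Next, let $M$ be simply connected with an effective $T^2$-action, and let $c$ be the involution that reverses both angular coordinates. Let $G\cong\Z_2^3$ be generated by $c$ and the elements of order two in $T^2$. The four elements outside $T^2$ have no isolated fixed points and act by $-1$ on $H^2(M;\R)$. Each of the $\chi$ fixed points of the torus is isolated for exactly one of the other three involutions. So $n(G)=\chi$ and $b^+_G=0$, and the right-hand side of \eqref{exact} equals $2b^+$.

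When $b^+=0$, every $G$-invariant Einstein metric with $s\ge0$ therefore has $W^+\equiv0$. A toric Einstein metric has $s>0$ by Bochner's theorem. It is invariant under such an involution $c$ by the polar reduction of T.~Liu, see \cite{CD}. We thus recover the case $b^+=0$ of the classification in \cite{LS}.

\section{Homology spheres}

We now prove Theorem \ref{D}. The manifold $M$ has a unique spin structure. The lifts of elements of $G$ to this structure form a compact group $\tilde G$, which is a central extension of $G$ by $\{\pm1\}$. The metric is not flat, since $\chi=2$. By Proposition \ref{vanish}, every $D_k$ is surjective, so $t_k$ is the character of $\tilde G$ on $\HH_k$. From \eqref{index} we get
\begin{equation}\label{dims}
\HH_0=0,\qquad\HH_1=\C,\qquad\dim\HH_2=4,\qquad\dim\HH_3=10,
\end{equation}
where $\HH_1$ consists of the constants. The aim is to show that $\HH_3\cong\Sym^2\HH_2$.

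\subsection{Fixed sets}

\begin{lemma}\label{fix}
The fixed set of an element $\gamma\ne1$ of finite order in $G$ is either two points or a 2-sphere.
\end{lemma}

\begin{proof}
By the Lefschetz formula, $\chi(\Fix\gamma)=2$. Let $\delta$ be a power of $\gamma$ of prime order $\ell$. Its fixed set has even codimension, has Euler characteristic $2$, and is a mod $\ell$ homology sphere by Smith theory. So it is two points or a 2-sphere, and it contains $\Fix\gamma$.

In the first case $\Fix\gamma=\Fix\delta$. In the second case $\gamma$ acts on the 2-sphere with finite order, and hence is conjugate there to an orthogonal map. Its fixed set has Euler characteristic $2$, so this map is a rotation or the identity.
\end{proof}

\subsection{Computation of the characters}

\begin{proposition}\label{chars}
Let $\tilde\gamma\in\tilde G$ have finite order, and let $p$ be any fixed point of its image $\gamma\in G$. Let $u$ and $v$ be the traces of $\tilde\gamma$ on the fibres of $S_+$ and $S_-$ at $p$. Then
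\begin{equation}\label{t23}
t_2(\tilde\gamma)=u+v,\qquad t_3(\tilde\gamma)=u^2+uv+v^2-2 .
\end{equation}
These are the traces of $\tilde\gamma$ on $(S_+\oplus S_-)_p$ and on its symmetric square.
\end{proposition}

\begin{proof}
The trace on $(S^k_+)_p$ is a polynomial $Q_k(u)$, with
\[
Q_0=1,\qquad Q_1=u,\qquad Q_2=u^2-1,\qquad Q_3=u^3-2u .
\]
The last sentence of the proposition follows from $\Sym^2(S_+\oplus S_-)=S^2_+\oplus(S_+\otimes S_-)\oplus S^2_-$. If $\gamma=1$, then $u=v=\pm2$, and \eqref{t23} follows from \eqref{dims}. Otherwise Lemma \ref{fix} leaves two cases.

\emph{Two fixed points.} Let $q$ be the other fixed point, with traces $u',v'$. If $d\gamma_p$ has rotation angles $a,b$, then up to a common sign $u=2\cos\frac{a+b}2$ and $v=2\cos\frac{a-b}2$. Hence
\[
\det(1-d\gamma_p)=16\sin^2\tfrac a2\,\sin^2\tfrac b2=(u-v)^2\neq0 .
\]
In the Atiyah--Bott formula \cite{AB}, an isolated fixed point contributes the difference of the traces on the two bundles, divided by this determinant. So
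\[
t_k(\tilde\gamma)=\frac{Q_k(u)}{u-v}+\frac{Q_k(u')}{u'-v'} .
\]
By \eqref{dims} we have $t_0=0$, which gives $u'-v'=-(u-v)$. We also have $t_1=1$, which then gives $u-u'=u-v$. Thus $u'=v$, and
\[
t_k(\tilde\gamma)=\frac{Q_k(u)-Q_k(v)}{u-v}.
\]
For $k=2,3$ this is \eqref{t23}.

This computation did not use the order of $\gamma$. On the round sphere, the elements with two isolated fixed points are dense in the stabiliser ${\rm Spin}(4)$ of any point $p$. By continuity, \eqref{t23} holds on the round sphere for every element of this stabiliser.

\emph{A fixed 2-sphere.} The sphere has self-intersection zero, since $H_2(M)=0$. Its normal bundle is therefore trivial, and $\gamma$ rotates it through a constant angle. So a tubular neighbourhood is equivariantly diffeomorphic, preserving orientation, to a neighbourhood of the fixed sphere of a rotation $\gamma_0$ of the round $S^4$.

These neighbourhoods are simply connected, so the diffeomorphism identifies their spin structures. It takes $\tilde\gamma$ to one of the two lifts $\tilde\gamma_0$. The fixed point theorem \cite{AS} expresses $t_k$ in terms of the fixed set and the equivariant bundles along it. Hence $t_k(\tilde\gamma)=t_k(\tilde\gamma_0)$, and \eqref{t23} follows from the case of the round sphere.
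\end{proof}

\subsection{Proof of Theorem D}

A point fixed by $\gamma$ is also fixed by $\gamma^2$. So Proposition \ref{chars} gives
\[
t_3(\tilde\gamma)=\tfrac12\big(t_2(\tilde\gamma)^2+t_2(\tilde\gamma^2)\big)
\]
for all elements of finite order. Such elements are dense in any compact Lie group. Therefore $\HH_3\cong\Sym^2\HH_2$ as representations of $\tilde G$.

The bundle $S_+\otimes S^2_+$ is the product of a quaternionic bundle and a real one. Its quaternionic structure is preserved by $\tilde G$ and is compatible with $D_2$. So $\HH_2$ is a quaternionic vector space of dimension two, with an invariant $L^2$ inner product. This gives a homomorphism $\tilde G\to{\rm Sp}(2)={\rm Spin}(5)$ that takes $-1$ to $-1$. It descends to
\[
\rho:G\to{\rm SO}(5).
\]
The usual isomorphisms for the spin representation of ${\rm Spin}(5)$ give
\begin{equation}\label{so5}
\Lambda^2\HH_2\cong\C\oplus(\R^5\otimes\C),\qquad
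\HH_3\cong\Sym^2\HH_2\cong\mathfrak{so}(5)\otimes\C ,
\end{equation}
where $G$ acts on the right-hand sides through $\rho$.

Suppose that $\gamma$ has finite order and fixes $p$. By Proposition \ref{chars}, its trace on $\Lambda^2\HH_2$ equals its trace on $\Lambda^2(S_+\oplus S_-)_p$, which is $2+uv$. Hence
\[
\tr\rho(\gamma)=1+uv=1+\tr d\gamma_p .
\]
By density this holds on all of $G_p$, so $\rho|_{G_p}\cong T_pM\oplus\R$. If $\rho$ had a non-trivial kernel, the kernel would contain an element $\gamma\ne1$ of finite order. At a fixed point of $\gamma$ we would have $d\gamma=1$, and so $\gamma=1$. This contradiction proves (i).

Now suppose that $(M,g)$ is not a round sphere. Then $W^+\not\equiv0$ by Lemma \ref{standard}. By Theorem \ref{A} and \eqref{so5}, the group $\rho(G)$ fixes a non-zero element $\xi\in\mathfrak{so}(5)$. Let $a\ge b\ge0$ be the rotation rates of $\xi$. Its centraliser in ${\rm SO}(5)$ is conjugate to $T^2$ if $a>b>0$, to ${\rm U}(2)$ if $a=b$, and to ${\rm SO}(2)\times{\rm SO}(3)$ if $b=0$. This proves (ii).

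Finally, as a representation of $G_p$,
\[
\mathfrak{so}(5)=\Lambda^2(T_pM\oplus\R)=\Lambda^2T_pM\oplus T_pM .
\]
So $\xi$ yields a non-zero invariant 2-form or vector at every point $p$. This proves (iii). \qed

\medskip
The integral homology hypothesis cannot be replaced by a rational one. The quotient of $S^2\times S^2$ by the simultaneous antipodal map is a positive Einstein rational homology sphere, and ${\rm SO}(3)\times{\rm SO}(3)$ acts on it effectively.

\section{Static solutions}

We prove Corollary \ref{E}. On the connected boundary of a static triple, $|\nabla V|$ is a positive constant $\kappa$. Let $t$ have period $2\pi/\kappa$, and form $M$ from $Y\times S^1$ by collapsing the circles over $\partial Y$. The metric
\[
g=h+V^2dt^2
\]
extends to an Einstein metric on $M$ with ${\rm Ric}=3g$, see \cite{Am}. Since $Y$ is simply connected with connected boundary, it is contractible and $\partial Y\cong S^2$. Thus $M\cong\partial(Y\times D^2)$ is a homology sphere.

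The function $V$ is a positive Dirichlet eigenfunction, so it is preserved by all isometries of $Y$. Let $r_1,r_2$ be the two reflections. Their restrictions to $\partial Y$ are distinct, because an isometry that fixes the boundary pointwise is the identity. By uniformisation, the isometry group of $\partial Y$ is conjugate to a subgroup of ${\rm O}(3)$. So $r_1$ and $r_2$ become reflections in two distinct great circles, and they have a common fixed point $p\in\partial Y$.

The maps $(y,t)\mapsto(r_jy,-t)$ and the translations in $t$ are orientation-preserving isometries of $M$ that fix $p$. Write $T_pM=T_p\partial Y\oplus\R^2$.
\begin{itemize}
\item The translations rotate $\R^2$. They fix no non-zero vector in $\R^2$ and no non-zero 2-form in $T_p\partial Y\otimes\R^2$.
\item The product $r_1r_2$ is a non-trivial rotation of $T_p\partial Y$, so it fixes no non-zero vector there.
\item The map $(r_1,-t)$ reverses the area forms of both planes.
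\end{itemize}
So $G_p$ fixes no non-zero vector and no non-zero 2-form. By Theorem \ref{D}(iii), $M$ is the unit round sphere. The fixed set of $t\mapsto-t$ is then an equatorial 3-sphere. It is the double of $Y$ along the totally geodesic surface $\partial Y$, and so $Y$ is a hemisphere. \qed

\end{document}
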